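\documentclass[11pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\Qp{\mathbb{Q}_p}
\def\E{\mathcal{E}}
\def\W{\mathcal{W}}
\def\U{\mathcal{U}}
\def\OO{\mathcal{O}}
\def\pp{\mathfrak{p}}
\def\bb{\mathbf{b}}
\def\ho{\widehat{\otimes}}
\def\eps{\varepsilon}
\def\Log{\mathrm{Log}}

\title{Eigenvarieties at Unramified Primes\\ Have Finitely Many Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Hilbert, Siegel and definite unitary eigenvarieties have finitely many irreducible components when $p$ is unramified in the base field. Nothing is assumed about the residual representations or the size of $p$. For the eigencurve, this answers a question of Coleman and Mazur for every prime and every tame level.
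\end{abstract}

\section{Introduction}

Fix a prime $p$. Coleman and Mazur \cite{CM98} asked several questions about the global shape of the eigencurve. Diao and Liu \cite{DL16} settled one of them by proving that the eigencurve has no punctures. This paper concerns another, which makes sense for any reductive group:
\begin{quote}
Is the number of irreducible components of an eigenvariety finite?
\end{quote}
An eigenvariety has infinite degree over the weight space, and its construction shows only that finitely many components meet a region of bounded slope. The issue is whether new components keep appearing as the slope grows.

The known results rest on exact formulas for slopes. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved the ghost conjecture of Bergdall and Pollack \cite{BP19} for $p\geq 11$ and residual representations that are reducible and very generic at $p$. They deduced finiteness for the corresponding parts of the eigencurve. Wang \cite{Wang} treats some non-generic cases. We know of no result in the literature for other groups. For Hilbert eigenvarieties, properness is studied in \cite{Zhu}, and the boundary is described in \cite{RZ} when $p$ splits completely.

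Our main result is the following. The spaces are specified in \S2.

\begin{theorem}\label{main}
For any prime $p$ and any tame level, each of the following has finitely many irreducible components.
\begin{enumerate}
\item[(1)] The Coleman--Mazur eigencurve.
\item[(2)] The cuspidal Hilbert eigenvariety of a totally real field $F$ in which $p$ is unramified.
\item[(3)] The eigenvariety of a definite unitary group in $n$ variables over such a field $F$, if the group is isomorphic to $\mathrm{GL}_n$ at the places above $p$.
\item[(4)] The cuspidal Siegel eigenvariety of any genus.
\end{enumerate}
\end{theorem}

Thus there is a finite set of classical forms such that every finite slope eigenform lies in an irreducible family through one of them. Part (4) uses the Galois representations supplied by Arthur's classification \cite{Art13}, and depends on that work. We do not treat ramified primes; the obstacle is explained at the end of \S5.

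We now outline the proof. It uses no formula for slopes and no information about reductions modulo $p$. As in \cite{DL16}, the starting point is that the Galois representations form a bounded family although their periods do not. In \S2 we reduce the theorem to showing that the least slope $\sigma$ on a component is bounded independently of the component. In \S3 we realize all the $(\varphi,\Gamma)$-modules on one annulus, with uniformly bounded matrices. Slopes are then read off from the growth of the triangulation. The action of $\Gamma$ gives a differential equation whose singularities lie on a sequence of circles.

Between two consecutive circles this equation has $n$ integer exponents, which record the growth rates of its solutions. In \S4 we construct analytic functions on the eigenvariety that are large only where the exponents are near prescribed values. The construction borrows from the theory of $p$-adic exponents of Christol--Mebkhout and Dwork \cite{ChMe97, Dwo97}. With a three circles inequality, these functions let us move along a component until the weight is extremely close to a chosen integral weight, while the exponents hardly change.

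Suppose $\sigma$ is large. We choose the integral weight so that the exponents are close to one another and in decreasing order. The move can then only lower the slope, up to small errors. In \S5 an index computation on a singular circle shows that if the slope does not drop, the growth rates cannot jump across that circle. In \S6 we deduce that $\sigma$ is at most a small multiple of itself, a contradiction. For $\mathrm{GL}_2/\QQ$, this forced drop corresponds to the near-Steinberg ranges of \cite{LTXZ}, which suggested our choice of weight.

\subsection*{Notations}
The valuation $v$ satisfies $v(p)=1$. We write $\log$ for the real logarithm to base $p$, and $\Log$ for the Iwasawa logarithm. Rigid spaces are defined over a sufficiently large finite extension $L_0$ of $\Qp$. A point means a $\overline{\QQ}_p$-point, and $L$ denotes a finite extension over which it is defined.

For an interval $I\subset(-\infty,0)$, let $\OO(I)$ be the ring of analytic functions on the annulus $\log|T|\in I$. Let $|\cdot|_x$ be the Gauss norm with $|T|_x=p^x$. If $\mu$ is a unit, then $\log|\mu|_x$ is affine in $x$, and its slope is the \emph{order} of $\mu$. The group $\Gamma=\ZZ_p^\times$ and the operator $\varphi$ act as usual. Put $t=\Log(1+T)$, $d_j=p^{j-1}(p-1)$ for $j\in\ZZ$, and $x_j=-1/d_j$. For $j\geq1$, the zeros of $t$ with $\log|T|=x_j$ are the roots of $Q_j=\varphi^{j-1}(\varphi(T)/T)$.

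\section{The eigenvariety $\E$}

In cases (2), (3) and (4), let $\W$ be the space of characters of $(\OO_F\otimes\ZZ_p)^\times\times\ZZ_p^\times$, of $((\OO_F\otimes\ZZ_p)^\times)^n$, and of $(\ZZ_p^\times)^g$ respectively, where $g$ is the genus. Consider the reduced eigenvariety over $\W$ built from overconvergent cohomology \cite{Han17}. Let $\E$ be the union of those components of dimension $\dim\W$ in which the classical cuspidal points that are unramified at $p$, regular and numerically non-critical are Zariski dense.

In case (3) this is the whole eigenvariety, as in \cite{Che04, BC09}. By the interpolation theorem \cite[Theorem 5.1.2]{Han17}, the reduced cuspidal eigenvarieties of \cite{AIP15, AIP16} are unions of components of $\E$. The same holds for the cuspidal eigencurve, after twisting by characters. The full eigencurve has only finitely many further components, all Eisenstein and ordinary. So (1) follows from (2) with $F=\QQ$.

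Put $n=2$ in case (2), and $n=2g+1$, $F=\QQ$ in case (4). For $\pp\mid p$, the field $K_\pp=F_\pp$ is unramified over $\Qp$.

\begin{prop}\label{axioms}
The space $\E$ has the following properties.
\begin{enumerate}
\item[(H1)] It is reduced and equidimensional of dimension $d$, and $\W$ is a finite union of open polydiscs of dimension $d$. For some $\alpha\in\OO(\E)^\times$, the weight map and $\alpha^{-1}$ give a finite morphism from $\E$ to a Fredholm hypersurface in $\W\times\mathbb{A}^1$.

\item[(H2)] For each $\pp$ there are a continuous $n$-dimensional pseudocharacter $G_{K_\pp}\to\OO(\E)$ and continuous characters $\delta_{\pp,1},\dots,\delta_{\pp,n}:K_\pp^\times\to\OO(\E)^\times$, whose restrictions to the units come from $\W$. For $z$ in a $p$-adically dense set of points, called \emph{good}, each pseudocharacter is the trace of a representation $V_{\pp,z}$ that is trianguline with parameter $(\delta_{\pp,i,z})_i$. With $s_{\pp,i}=v(\delta_{\pp,1}\cdots\delta_{\pp,i}(p))$, the slope $s=v(\alpha)$ equals $\sum_\pp\sum_{i<n}s_{\pp,i}$.

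\item[(H3)] Each component of $\W$ contains a closed unit polydisc $\U$, with coordinates $y$, on which the following holds. For $y\in\ZZ^d$ the character $\delta_{\pp,i}/\delta_{\pp,n}$ is given on units by $\prod_\tau\tau^{k_{\pp,i,\tau}(y)}$, where $\tau$ runs over the embeddings of $K_\pp$ and $k$ is an integer-valued affine function. Moreover, one of the following holds:
\begin{enumerate}
\item[(a)] the linear part of $(k_{\pp,i,\tau})_{i<n}$ is surjective over $\QQ$;
\item[(b)] $F=\QQ$, the product $\delta_i\delta_{n+1-i}$ is independent of $i$, and the linear part of $k$ maps onto the space of vectors with $k_n=0$ and $k_i+k_{n+1-i}$ independent of $i$.
\end{enumerate}

\item[(H4)] There is $m_0\geq1$ such that, at all good points over $\U$, every eigenvalue $\lambda$ of every element of $G_{K_\pp}$ satisfies $v(\lambda^{m_0}-1)\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Property (H1) is part of the construction. We take for $\alpha$ the eigenvalue of the normalized compact operator corresponding to $\prod_\pp\prod_{i<n}\delta_{\pp,1}\cdots\delta_{\pp,i}(p)$.

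The global pseudocharacter is interpolated from the classical points \cite[Proposition 7.1.1]{Che04}; in case (4) we use the standard representation. At the classical points above, the local representations are crystalline and strictly trianguline with the stated parameters. The global triangulation theorem (\cite[Corollary 6.3.10]{KPX}, see also \cite{Liu15}) says that a family which is strictly trianguline at a Zariski dense set of points is trianguline, with the interpolated parameters, on a dense Zariski open set. Apply it to the space of framed semisimple global representations over a dense Zariski open subset of each component. This gives (H2).

For (H3), each component of $\W$ contains an algebraic weight $w_0$. Take the weights $w_0\prod_m\chi_m^{ay_m}$, where the $\chi_m$ form a basis of the algebraic weights and $a$ is sufficiently divisible. We get (a) in cases (2) and (3), and (b) in case (4).

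Property (H4) is a form of Pan's observation \cite{Pan} that Hecke operators act analytically on overconvergent forms. We may assume that the level is neat. Every point of weight $w\in\U$ occurs in $H^*(Y,\mathbf{D}_w)$. Here $Y$ is the locally symmetric space of Iwahori level, and $\mathbf{D}_w$ is the Banach space of distributions for a radius depending only on $\U$. An open normal subgroup of the Iwahori subgroup, independent of $w$, acts trivially on the reduction $\mathbf{D}_w^\circ/p$ of the unit ball. Let $Y'\to Y$ be the corresponding cover. Let $\mathfrak a$ be the annihilator of $H^*(Y',\mathbb{F}_p)$ in the unramified Hecke algebra over $\ZZ_p$; it has finite index.

Let $\mathsf T\in\mathfrak a$ and $m=\dim Y+1$. By the Hochschild--Serre spectral sequence, $\mathsf T^m$ kills $H^*(Y,\mathbf{D}_w^\circ/p)$. So it maps $H^*(Y,\mathbf{D}_w^\circ)$ into $pH^*(Y,\mathbf{D}_w^\circ)$. The image of $H^*(Y,\mathbf{D}_w^\circ)$ in any bounded slope part of $H^*(Y,\mathbf{D}_w)$ is a lattice. Hence the eigenvalues of $\mathsf T$ there have valuation at least $1/m$.

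Each eigensystem over $\U$ therefore takes values modulo $p^{1/m}$ in a finite ring of bounded order. By the Chebotarev density theorem, all characteristic polynomials of Galois elements have coefficients in this ring. Modulo $p^{1/m}$ they then divide $X^{m'}-1$, for some $m'$ independent of the point. Multiplying $m'$ by a power of $p$ gives (H4).
\end{proof}

From now on we use only (H1)--(H4). At good points we have $s_{\pp,i}\geq0$ and $s_{\pp,n}=0$, because the $(\varphi,\Gamma)$-modules are \'etale. In particular $s\geq 0$ everywhere. We shall prove the following.

\begin{theorem}\label{bounded}
Assume (H1)--(H4). There is $s_0$ such that every irreducible component of $\E$ has a point of slope at most $s_0$ over one of the polydiscs $\U$.
\end{theorem}

This implies Theorem \ref{main}, since the locus $s\leq s_0$ over $\U$ is affinoid and so meets finitely many components.

Let $Z$ be an irreducible component of $\E$. It maps onto a component of the Fredholm hypersurface, which is again a Fredholm hypersurface \cite[\S4]{Con99}. So its image is Zariski open in a component of $\W$. In particular $Z$ has points over each polydisc $B(y^*,r)=\{|y-y^*|\leq p^{-r}\}\subset\U$.

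\begin{lemma}\label{max}
Let $\psi$ be a bounded analytic function on the part of $Z$ over $B(y^*,r_0)$, and let $\kappa>0$ be rational. For integers $r\geq r_0$ put
\[
\Psi(r)=\sup\{\log|\psi(z)|-\kappa s(z): z\in Z,\ y(z)\in B(y^*,r)\}.
\]
Then $\Psi$ is convex. If $\Psi(r)$ is finite, it is attained at a good point with $y=y^*+p^ry'$, where the reduction of $y'$ avoids any prescribed hypersurface.
\end{lemma}

\begin{proof}
Let $X\subset B(y^*,r_0)$ be an affinoid subdomain. Let $G=\psi'\alpha^b$, with $b\geq1$ and $\psi'$ bounded and not identically zero over $X$. For a large integer $h$, we have $|G|<\sup|G|$ uniformly on the locus $s\geq h$. So $\sup|G|$ is attained on the affinoid $Y=\{z\in Z:y\in X,\ s\leq h\}$. Scale $G$ so that $\sup|G|=1$.

The function $p^h\alpha^{-1}$ makes $Y$ finite over the product of $X$ and the unit disc. Hence the canonical reduction $\widetilde Y$ is finite over $\widetilde X\times\mathbb{A}^1$ \cite[6.3.5]{BGR}. It is equidimensional of dimension $d$. On the nonempty open set $\widetilde G\neq0$ the last coordinate vanishes. This set is thus quasi-finite over $\widetilde X$, and its image contains a nonempty open subset of $\widetilde X$. Take $X=B(y^*,r)$ and $G=\psi^a\alpha^b$ with $b/a=\kappa$. Since the fibres of the reduction map are open, we get the second assertion.

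Let $r<r'<r''$, with $\Psi(r')$ finite. It is attained at a point with $|y_1-y_1^*|=p^{-r'}$. Now take
\[
X=\{p^{-r''}\leq|y_1-y_1^*|\leq p^{-r},\ |y_m-y_m^*|\leq|y_1-y_1^*|\text{ for all }m\},
\]
and $G=(y_1-y_1^*)^{-c}\psi^a\alpha^b$ with $c\in\ZZ$. The space $X$ is the product of an annulus and a polydisc. So $|G|$ attains its maximum at a point where $|y_1-y_1^*|$ is $p^{-r}$ or $p^{-r''}$. Thus $\Psi(r')+\theta r'\leq\max(\Psi(r)+\theta r,\Psi(r'')+\theta r'')$ for all $\theta=c/a\in\QQ$, which is convexity.
\end{proof}

\section{Families of $(\varphi,\Gamma)$-modules}

In \S\S3--5 we work over $\U$ and at one place $\pp$, which we drop from the notation. Put $f=[K:\Qp]$, $q=p^f$ and $\phi=\varphi^f$. Let $w_i(y)$ be the character that agrees with $\delta_i$ on units and is trivial on $p$. It defines a Galois character. Twisting by $w_n^{-1}$ preserves (H2)--(H4), so we assume $w_n=1$.

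A $(\varphi,\Gamma)$-module for $K$ with coefficients in $L$ is a product of $f$ modules over the Robba ring of $L$. We write $D(V)$, or $D(\delta)$ in rank one, for the factor at a fixed embedding of $K$. It carries $\phi$ and $\Gamma$. Let $\nabla$ be the action of the Lie algebra of $\Gamma$, and put
\[
\vartheta=\frac{T}{(1+T)t}\nabla .
\]
On functions, $\vartheta=T\,d/dT$.

\subsection{Uniform bases}

Since the residual representations may be reducible, we need the theorem of Berger and Colmez with noncommutative coefficients.

\begin{prop}\label{basis}
Let $A$ be a Banach $L_0$-algebra with unit ball $A^\circ$, and let $\rho:G_K\to(A^\circ)^\times$ be continuous. There are $x_*<0$, a unit $\Phi$ of $A\ho\OO([x_*,0))$, and a continuous cocycle $(G_\gamma)_{\gamma\in\Gamma}$ of units of this ring, with the following property. For every continuous homomorphism $A\to M_n(L)$, the module $D(V)$ of the resulting representation has a basis in which $\phi$ and $\gamma$ act by the images of $\Phi$ and $G_\gamma$.
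\end{prop}

\begin{proof}
Choose a finite Galois extension $K'/K$ with $\rho\equiv1\pmod{12p}$ on $G_{K'}$. Write $H_K$ for the kernel of the cyclotomic character. The successive approximations of \cite[\S3.2]{BeCo08} use only sums, products, geometric series, and operators acting on the period ring. They therefore apply with $A$ in place of a matrix algebra. As in \cite[\S4.2]{BeCo08}, they give a unit $X\equiv1\pmod p$ of $A^\circ\ho\widetilde{\mathbf A}^{\dagger}$ such that $U_g=X^{-1}\rho(g)g(X)$ lies in $A\ho\mathbf B^\dagger_{K'}$ and is trivial on $H_{K'}$. By \cite[Lemme 3.2.5]{BeCo08}, $X^{-1}\varphi(X)$ lies in the same ring.

To descend to $K$, choose $\theta\in\mathbf A_{K'}^\dagger$ whose reduction generates a normal basis for the extension of fields of norms. Put $X'=\sum_hU_hh(\theta)$, with $h$ running over $H_K/H_{K'}$. Modulo $p$, this is the image of $\sum_h h(\bar\theta)[h]$, which is a unit in the group algebra. So $X'$ is invertible on a smaller annulus. The element $XX'$ is fixed by $\rho(h)\otimes h$ for all $h\in H_K$. Replace $X$ by $XX'$. Then $U_g$ and $X^{-1}\phi(X)$ have coefficients in $\mathbf B_K^\dagger=K\otimes\mathbf B_{\Qp}^\dagger$, and we project to the chosen embedding.
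\end{proof}

For each good point $z$ over $\U$, choose a stable lattice in $V_z$ and a basis of it. Let $\rho$ be the product of the resulting representations $\rho_z$. Let $A$ be the closure of the $L_0$-span of $\rho(G_K)$ for the supremum norm.

We check that $\rho$ is continuous. By (H4) and the Cayley--Hamilton theorem, $(\rho(g)^{m_0}-1)^n\equiv0\pmod p$. So for each $m$ there is $m'$ with $\rho(g)^{m'}\equiv1\pmod{p^m}$ for all $g$. The group $G_K$ is topologically finitely generated, and a finitely generated profinite group of finite exponent is finite \cite{Zel}. Hence one open subgroup acts trivially modulo $p^m$ for all $z$.

Proposition \ref{basis} now gives each $D=D(V_z)$ a basis $\bb$ over $[x_*,0)$. Let $\|\cdot\|_x$ be the maximum of the norms $|\cdot|_x$ of the coordinates. We use the same notation on exterior powers and twists. For any nonzero section $g$, the function $\log\|g\|_x$ is convex. On a fixed compact interval, we have the following.
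\begin{itemize}
\item The matrices of $\phi$ and of the elements of $\Gamma$ are bounded independently of $z$, and so are their inverses and the operator $\nabla$. A fixed open subgroup of $\Gamma$ satisfies $\|\gamma-1\|_x\leq p^{-2}$.
\item Away from the $x_j$, the matrix of $\vartheta^m\bb$ in the basis $\bb$ comes from $A\ho\OO(I)$. The trace maps $A$ continuously to the bounded analytic functions on $\E|_\U$. So the Laurent coefficients of the trace of this matrix are bounded analytic functions of $z$.
\end{itemize}
We also apply Proposition \ref{basis} to $w_i$, with $A=\OO(\U)$. This gives generators $b_i$ of $D(w_i(y))$ on which $\phi$ and $\Gamma$ act by units analytic in $y$. The module $D(\delta_i)$ is obtained by multiplying $\phi$ by $\delta_i(p)$. We take $x_*>x_f$ to work for all these modules.

\subsection{The functions $u_i$}

Suppose that a vector $\mathbf a$ over the Robba ring satisfies $\phi(\mathbf a)=B\mathbf a$, with $B$ invertible on $[x_*,0)$. If $\mathbf a$ converges on $[x/q,0)$ with $x\geq x_*$, then so does $\phi(\mathbf a)$, and hence $\mathbf a$ converges on $[x,0)$. Also, a zero of $\mathbf a$ at radius $x$ produces one at radius $x/q$. It follows that isomorphisms and triangulations of our modules are defined on all of $[x_*,0)$.

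Let $D_1\subset\dots\subset D_n=D$ be the triangulation at a good point. Let $E_i\in\bigwedge^iD$ be the generator of $\det D_i$ corresponding to $b_1\cdots b_i$, and put $u_i(x)=\log\|E_i\|_x$ and $u_0=0$. Fix $j_0$ with $qx_{j_0}\geq x_*$.

Constants written $c_0$, $C_0$ or $O_0(\cdot)$ depend only on the data in (H1)--(H4) and the choices just made. Later we introduce small numbers $\eps$ and $\eta$. Constants written $c$, $C$ or $O(\cdot)$ may depend on these too. All constants are positive, may change from line to line, and are independent of the point and of the component.

\begin{lemma}\label{slopes}
For $x\in[x_{j_0},x_{j_0+f+1}]$ we have
\[
u_i(x/q)-u_i(x)=s_i+O_0(1),\qquad c_0s_i-C_0\leq u_i'(x)\leq C_0(s_i+1).
\]
\end{lemma}

\begin{proof}
The vector $\phi(E_i)$ equals $\delta_1\cdots\delta_i(p)E_i$ times a unit that is bounded above and below. Since $|\phi(g)|_{x/q}=|g|_x$, this gives the first formula, and also the same formula at $qx$. By convexity, $u_i'(x)$ lies between the mean slopes of $u_i$ on $[qx,x]$ and on $[x,x/q]$.
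\end{proof}

\subsection{The graded pieces}

For an embedding $\tau$, viewed as a character of $K^\times$, the module $D(\tau)$ is an ideal of the Robba ring. Its zeros are simple and are the roots of the $Q_m$ for $m$ in one class modulo $f$ \cite[\S6.2]{KPX}. We label $\tau$ by this class, and so write $k_{i,m}(y)$ for $m\in\ZZ$.

\begin{lemma}\label{rankone}
For $j\geq j_0$ there is an integer-valued affine function on $\ZZ^d$ of the form
\[
N_{i,j}(y)=\sum_{m\leq j}k_{i,m}(y)d_m+\mathrm{const},
\]
the series being summed in $\mathbb R$, with the following property. Let $I\subset(x_j,x_{j+1})$ be a compact interval, let $y^*\in\ZZ^d$, and let $y\in B(y^*,r)$, with $r$ large in terms of $I$. Then $D(w_i(y))$ has a generator $\bar v_i=\mu^{-1}b_i$ over $I$, where $\mu$ is a unit of order $N_{i,j}(y^*)$, such that
\[
\vartheta\bar v_i=e_i\bar v_i,\qquad e_i=N_{i,j}(y)-N_{i,j}(y^*),\qquad \gamma\bar v_i=(1+O(p^{-r}))\bar v_i\quad(\gamma\in\Gamma).
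\]
The constant in the last formula depends on $I$, but not on $y^*$.
\end{lemma}

\begin{proof}
For $y\in\ZZ^d$, the module $D(w_i(y))$ is an unramified twist of a fractional ideal. So $b_i=\mu h$, where $h$ is a meromorphic $\Gamma$-invariant eigenvector of $\phi$, and $\mu$ has multiplicity $k_{i,m}$ at the roots of $Q_m$ and no other zeros or poles. Let $N_{i,j}(y)$ be the order of $\mu$ on $(x_j,x_{j+1})$. Then $N_{i,j}-N_{i,j-1}=k_{i,j}d_j$. Moreover $qN_{i,j}-N_{i,j+f}$ is the order of $\phi(b_i)/b_i$, which is constant because $\U$ is connected. These two relations give the formula for $N_{i,j}$.

Write $\vartheta b_i=a(y,T)b_i$. At integral $y$ we have $a=\vartheta\mu/\mu$, which has constant term $N_{i,j}(y)$. By analytic continuation, the constant term is $N_{i,j}(y)$ for all $y$. On a slightly larger interval, $a(y,T)-a(y^*,T)=O(p^{-r})$. So on $I$ this difference equals $e_i+\vartheta g$ with $g=O(p^{-r})$. Take the function $\mu$ belonging to $y^*$ and multiply it by $\exp(g)$. The last formula holds because $\gamma b_i/b_i$ is analytic in $y$.
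\end{proof}

The functions $N_{i,j}$ for $f$ consecutive values of $j$ determine the $k_{i,m}$, and $N_{i,j+f}=qN_{i,j}+O_0(1)$. By (H3), the linear part of $N_{i,j}-N_{i',j}$ is nonzero for $i\neq i'$.

\begin{defn}\label{generic}
A good point with $y=y^*+p^ry'\in B(y^*,r)$ is \emph{$r$-generic at $y^*$} if the following holds for all $\pp$, all $i\neq i'$ and all $j_0\leq j\leq j_0+f$. If $\ell$ is the primitive integral linear form proportional to the linear part of $N_{i,j}-N_{i',j}$, then the reduction of $\ell(y')$ is not in $\mathbb F_p$.
\end{defn}

This condition depends only on $y^*$ modulo $p^r$. It implies
\begin{equation}\label{nonres}
|e_i-e_{i'}+l|\geq\max(|l|,c_0p^{-r})\qquad(i\neq i',\ l\in\ZZ).
\end{equation}

\section{Exponents on annuli}

Let $\eta>0$ be small, and put $I_j=[x_j+\eta,x_{j+1}-\eta]$ for $j_0\leq j\leq j_0+f$. In this section we fix $j$ and write $I=I_j$, $I'=[x_j+\eta/2,x_{j+1}-\eta/2]$ and $N_i=N_{i,j}(y^*)$. The archimedean absolute value of an integer is written $|\cdot|_\infty$.

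\begin{lemma}\label{split}
Let $z$ be $r$-generic at $y^*$, with $r$ large. Over $I'$, each $\bar v_i$ has a unique lift $v_i\in D_i$ with $\vartheta v_i=e_iv_i$. For $x\in I'$ and $g_i\in\OO(I')$,
\begin{gather}
\log\Big\|\sum g_iv_i\Big\|_x=\max_i\log\|g_iv_i\|_x+O(r),\label{crude}\\
\log\|v_1\wedge\dots\wedge v_i\|_x=u_i(x)-(N_1+\dots+N_i)x+\mathrm{const}.\label{wedge}
\end{gather}
Each $\log\|v_i\|_x$ is affine up to $O(r)$. Finally $\gamma v_i=\exp(e_i\Log(\gamma T/T))v_i$ for $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
On $D_{i'}/D_{i'-1}$ the operator $\vartheta-e_i$ is diagonal in the basis $T^l\bar v_{i'}$. By \eqref{nonres} it is bijective if $i'\neq i$. Hence it is bijective on $D_{i-1}$, which gives $v_i$. Formula \eqref{wedge} is clear.

For \eqref{crude} we may assume by continuity that $x$ is irrational. Extend scalars to the field $\OO([x,x])$. We use the following elementary fact: if an operator of norm at most $C$ is bounded below by $a\leq1$ on a stable closed subspace and by $a'\leq 1$ on the quotient, then it is bounded below by $aa'/\max(1,C)$. So $\vartheta-e_i$ is bounded below by $p^{-O(r)}$ on $D_{i-1}$. For $g\in D_{i-1}$ we get
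\[
\|g\|_x\leq p^{O(r)}\|(\vartheta-e_i)(g-v_i)\|_x\leq p^{O(r)}\|g-v_i\|_x .
\]
Thus $v_i$ has distance at least $p^{-O(r)}\|v_i\|_x$ from $D_{i-1}$, which proves \eqref{crude}. The functions $\log\|v_i\|_x$ are convex. By \eqref{crude} their sum is within $O(r)$ of the affine function $\log\|v_1\wedge\dots\wedge v_n\|_x$. So each is affine up to $O(r)$.

Twist the action of $\Gamma$ by the cocycle $\exp(-e_i\Log(\gamma T/T))$. The kernel of the new Lie algebra action is $Lv_i$. So $\Gamma$ acts on this line by a character of finite order. By Lemma \ref{rankone} its values are $1+O(p^{-r})$, so it is trivial.
\end{proof}

Put $H=\bigoplus Lv_i$. Every section of $D$ is a convergent sum of elements of the spaces $T^lH$, $l\in\ZZ$. Let $\Pi_l$ be the projection to $T^lH$.

We shall need $r$ larger than the slope, and then \eqref{crude} is too weak. To improve it, let $M$ be a large integer and $S=M^{12}$. Let $r_0$ be an integer with $p^{r_0}\asymp M^8$. Assume that the entries of $y^*$ have archimedean size $O(M^{10})$.

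\begin{defn}
Integers $\lambda_1,\dots,\lambda_n$ are \emph{exponents} of $z$ on $I$ if $H$ has a basis $h_1,\dots,h_n$ such that
\begin{equation}\label{orth}
\log\Big\|\sum g_ah_a\Big\|_x=\max_a(\log|g_a|_x+\lambda_ax)+O(M^4)\qquad(x\in I,\ g_a\in\OO(I)).
\end{equation}
\end{defn}

If exponents exist, the operators $\Pi_l$ have norm at most $p^{O(M^4)}$. To detect exponents, put
\[
P(X)=\prod_{0<|m|_\infty\leq S}\Big(1-\frac Xm\Big)=\binom{S+X}{S}\binom{S-X}{S},\qquad P_l(X)=\prod_{i=1}^nP(X-l-e_i).
\]
For $l\in\ZZ$ and $0\leq m<n$, let $\psi_{l,m}(z)$ be the constant term of the trace of the matrix of $(\vartheta-l)^mP_l(\vartheta)\bb$. The $e_i$ are affine in $y$. So by \S3.1, $\psi_{l,m}$ is a bounded analytic function on $\E|_\U$.

\begin{lemma}\label{DR}
At good points over $B(y^*,r_0)$, the operator $(\vartheta-l)^mP_l(\vartheta)$ has norm at most $p^{O(M^4)}$ for $\|\cdot\|_x$, $x\in I$. Hence $\log|\psi_{l,m}|\leq O(M^4)$ at all points over $B(y^*,r_0)$.
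\end{lemma}

\begin{proof}
If $v(e)\geq r_0$, then $(1+X)^e$ converges and is bounded by $1$ for $v(X)>p^{-r_0}$. Thus $\log|\binom ek|\leq kp^{-r_0}$. By Lemma \ref{rankone}, the generic radius of convergence of each graded piece at $x$ is at least $R=p^{x-p^{-r_0}}$. The same then holds for $D$.

The theorem of Dwork and Robba (\cite{DR80}, \cite[\S IV.3]{DGS}) says that, if the generic radius is at least $R$, the matrices $G_k$ of $(d/dT)^k$ satisfy
\[
|G_k/k!|_xR^k\leq k^{n-1}\max_{i<n}|G_i|_xR^i\qquad(k\geq1).
\]
With the Leibniz rule, it shows that $\binom\vartheta k=T^k(d/dT)^k/k!$ has norm at most $p^{O(M^4)}$ for $k=O(S)$. By Vandermonde's identity, the values of $(X-l)^mP_l(X)$ at the integers have absolute value at most $p^{O(M^4)}$. So do its coefficients in the basis $\binom Xk$. This proves the first claim. The second follows because good points are dense.
\end{proof}

\begin{prop}\label{exponents}
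Let $z$ be $r$-generic at $y^*$, with $s(z)=O(M^{11})$. Assume that $r=r_0+1$ or $M\leq r\leq2M^{11}$. Then $z$ has exponents on $I$. Any exponents $\lambda_a$ have the following properties.
\begin{enumerate}
\item[(i)] If $|l|_\infty\leq S/2$, then $\log|\psi_{l,m}(z)|\leq O(M^4)-c\min(S,|l+\lambda_1|_\infty,\dots,|l+\lambda_n|_\infty)$.
\item[(ii)] Suppose that the $\lambda_a$ are $O(M^{10})$ and differ pairwise by at least $M^5$. Then for each $a$ there are $l=-\lambda_a+O(M^4)$ and $m$ with $\log|\psi_{l,m}(z)|\geq-O(M^4)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas \ref{slopes} and \ref{split}, each $\log\|v_i\|_x$ varies by $O(M^{11})$ on $I'$. Apply \eqref{crude} to the vectors of $\bb$ at the two ends of $I'$. This gives
\begin{equation}\label{tail}
\log\|\Pi_l\bb\|_x\leq O(M^{11})-\eta|l|_\infty/2\qquad(x\in I).
\end{equation}
The operator $P_l(\vartheta)$ kills $T^{l'}H$ for $0<|l'-l|_\infty\leq S$. By \eqref{tail} and Lemma \ref{DR}, for $|l|_\infty\leq S/2$ we get
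\begin{equation}\label{peak}
(\vartheta-l)^mP_l(\vartheta)\bb=(\vartheta-l)^mP_l(\vartheta)\Pi_l\bb+O(p^{-cS}).
\end{equation}

Let $R(X)$ be the polynomial of degree less than $n$ with $R(e_i)P_0(e_i)=1$ for all $i$. Its coefficients have absolute value at most $M^{O(1)}$. Indeed, if $r=r_0+1$, then \eqref{nonres} gives $|P_0(e_i)|\geq1$ and $|e_i-e_{i'}|\geq cM^{-8}$, and we use Lagrange interpolation. If $r\geq M$, then $|P_0-1|<1$ on the disc $|X|\leq1/(pS)$, and we apply Weierstrass division to $1/P_0$ on that disc. Since $R(\vartheta-l)P_l(\vartheta)$ is the identity on $T^lH$,
\begin{equation}\label{proj}
\Pi_l\bb=R(\vartheta-l)P_l(\vartheta)\bb+O(p^{-cS}).
\end{equation}
Together with \eqref{tail}, this shows that $\log\|\Pi_l\bb\|_x\leq O(M^4)$ for all $l\in\ZZ$ and $x\in I$.

We now use Dwork's determinant argument \cite{Dwo97}. By multilinearity,
\[
1=\sum_{l_1,\dots,l_n}\det(\Pi_{l_1}\bb_1,\dots,\Pi_{l_n}\bb_n).
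\]
Some summand has a constant term of absolute value at least $1$, and so has norm at least $1$ at every $x$. For this summand, write $\Pi_{l_a}\bb_a=T^{l_a}h_a$ and $\lambda_a=-l_a$. Then the $h_a$ form a basis of $H$. By Cramer's rule, the matrix of the $T^{l_a}h_a$ and its inverse are bounded by $p^{O(M^4)}$. This is \eqref{orth}.

Now let $\lambda_a$ be any exponents. Write $\bb=(T^{-\lambda_a}h_a)_a\,B$, with $B=\sum B_kT^k$ and $B^{-1}=\sum B_k'T^k$. Both matrices are bounded by $p^{O(M^4)}$ on $I$. So at the midpoint of $I$ their $k$-th terms are bounded by $p^{O(M^4)-c|k|_\infty}$. The vectors $\Pi_l\bb$ are obtained by keeping only the term of degree $l+\lambda_a$ in row $a$ of $B$. With \eqref{peak} and Lemma \ref{DR}, this gives (i).

The constant term of the trace of the matrix of $\Pi_l\bb$ is $\theta_l=\sum_a\theta_{a,l+\lambda_a}$, where $\theta_{a,k}=(B_kB'_{-k})_{aa}$. We have $\sum_k\theta_{a,k}=1$ and $\log|\theta_{a,k}|\leq O(M^4)-c|k|_\infty$. Under the hypothesis of (ii), the sum of the $\theta_l$ over $|l+\lambda_a|_\infty\leq CM^4$ is therefore a unit, for a suitable $C$. So one of these $\theta_l$ has absolute value at least $1$. Now (ii) follows from \eqref{proj}.
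\end{proof}

\section{Inner exponents vs.\ outer exponents}

In this section we compare the exponents on the two sides of the circle $x_j$, for $j_0<j\leq j_0+f$. Let $\sigma\asymp M^{10}$. We take $\eps$ small, then $\eta$ small in terms of $\eps$, and then $M$ large. The \emph{increment} of a function on $[x',x'']$ is its value at $x''$ minus its value at $x'$. We write $|I_j|$ for the length of $I_j$.

\begin{prop}\label{jump}
Let $z$ be $r$-generic at $y^*$, with $r\geq M^{11}$. Suppose that $z$ has exponents $\lambda_{i,j-1}$ on $I_{j-1}$ and $\lambda_{i,j}$ on $I_j$. Put $\nu_{i,j'}=\lambda_{i,j'}+N_{i,j'}(y^*)$ for $j'=j-1,j$. Assume that
\begin{enumerate}
\item[(a)] $\nu_{i,j'}=O_0(\sigma)$ and $\eps\sigma\leq\lambda_{i,j'}-\lambda_{i+1,j'}\leq C_0\eps\sigma$;
\item[(b)] for $i<n$, the increment of $\log\|v_1\wedge\dots\wedge v_i\|_x$ on $I_j$ is at least $(\lambda_{1,j}+\dots+\lambda_{i,j})|I_j|-O_0(\eta\sigma)$.
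\end{enumerate}
Then $\nu_{i,j}\geq\nu_{i,j-1}-O_0(\eps\sigma)$ for every $i$.
\end{prop}

We keep these hypotheses throughout the section. The first step is to show that $\Gamma$ acts almost trivially on $H$ just outside the circle.

\begin{lemma}\label{almost}
For $x$ in the left half of $I_j$, $h\in H$ and $\gamma\in\Gamma$, we have $\|\gamma h-h\|_x\leq p^{-c_0\eps\sigma}\|h\|_x$.
\end{lemma}

\begin{proof}
Write $I_j=[x',x'']$, and drop the index $j$. Rescale the $h_a$ so that \eqref{orth} holds with $\lambda_a(x-x')$ in place of $\lambda_ax$. Let $\xi_J$, for $J\subset\{1,\dots,n\}$ of size $i$, be the Pl\"ucker coordinates of $H\cap D_i$, scaled to have maximum $1$. The increment in (b) equals
\[
\max_J\Big(\log|\xi_J|+|I_j|\sum_{a\in J}\lambda_a\Big)+O(M^4).
\]
For $J\neq\{1,\dots,i\}$, the sum is smaller than $\lambda_1+\dots+\lambda_i$ by at least $\eps\sigma$. So (b) forces $\log|\xi_{\{1,\dots,i\}}|\geq-O_0(\eta\sigma)$. By Cramer's rule, $H\cap D_i$ contains a vector $h_i^*=h_i+\sum_{a>i}\xi_{ai}h_a$ with $\log|\xi_{ai}|\leq O_0(\eta\sigma)$. Since the $\lambda_a$ decrease, the basis $h_i^*$ satisfies the same formula \eqref{orth} on $I_j$, with error $O_0(\eta\sigma)$.

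We have $\vartheta h_i^*=e_ih_i^*+\sum_{a<i}n_{ai}h_a^*$ with $n_{ai}\in L$. As $\vartheta$ is bounded at $x''$,
\[
\log\|n_{ai}h_a^*\|_x-\log\|h_i^*\|_x\leq O_0(\eta\sigma)-(\lambda_a-\lambda_i)(x''-x).
\]
Also $v(e_i)\geq M^{11}$. So $\vartheta|_H$ has norm at most $p^{-c_0\eps\sigma}$ on the left half of $I_j$. By Lemma \ref{split}, $\gamma h=\sum_m\Log(\gamma T/T)^m\vartheta^mh/m!$, and the lemma follows.
\end{proof}

Put $J=[x_j-4\eta,x_j+4\eta]$. Let $\beta$ be $p^{\lceil\sigma\rceil}$ times a unit whose reduction is not in $\mathbb F_p$. Then $|l+\beta|\geq|\beta|$ for all $l\in\ZZ$. For a $\Gamma$-module over $\OO(J)$, we twist the action by the cocycle $\exp(\beta\Log(\gamma T/T))$. This replaces $\vartheta$ by $\vartheta+\beta$; its only purpose is to make the operator below Fredholm.

Let $\gamma_0$ generate $1+2p\ZZ_p$, and let $\Delta$ be the torsion subgroup of $\Gamma$. Using the twisted action, define
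\[
\Theta=\frac{\gamma_0}{\#\Delta}\sum_{\gamma\in\Delta}\gamma\;-\;1 .
\]
In $\Qp[\Gamma]$, this element divides $\gamma_0-1$. For our modules the twisted $\nabla$ is a constant multiple of the logarithm of a fixed power of $\gamma_0$. It is therefore the product of $\Theta$ and a uniformly bounded operator commuting with $\Theta$. In particular
\begin{equation}\label{Theta}
c\|(\vartheta+\beta)g\|_x\leq\|\Theta g\|_x\leq C\|g\|_x\qquad(x\in J).
\end{equation}

Fix $i$, and let $D'=D\otimes D(w_i)^{-1}$ over $\OO(J)$, with basis $\bb\otimes b_i^{-1}$.

\begin{lemma}\label{index}
The operator $\Theta$ on $D'$ is Fredholm of index $-n$, and $\Theta D'+Q_jD'\neq D'$.
\end{lemma}

\begin{proof}
Consider first the module $\OO(J)$. Here $\vartheta+\beta$ is bijective and bounded below by $|\beta|$. So $\Theta$ is bounded below by $c|\beta|$. Its image contains the image of the twisted $\nabla$, which is $Q_j\OO(J)$. The group $\Gamma$ permutes the roots of $Q_j$ transitively, and the twisting cocycle equals $1$ at a root fixed by $\gamma$. So $\OO(J)/Q_j$ is the regular representation of $(\ZZ/p^j)^\times$. The only character killed by $\Theta$ is the trivial one. Hence $\Theta$ is injective on $\OO(J)$, with cokernel of dimension one.

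The same holds if the action is further multiplied by a cocycle $1+O(p^{-r})$, because $p^{-r}$ is much smaller than $|\beta|$. By the proof of Lemma \ref{rankone}, each graded piece of $D'$ is $Q_j^k$ times a module of this kind, for some $k\in\ZZ$. Passing to a stable subspace of finite codimension does not change the index. So each graded piece has index $-1$, and $D'$ has index $-n$.

The $i$-th graded piece is exactly $\OO(J)$. Thus $\Theta$ is not invertible on a subquotient of the finite-dimensional space $D'/Q_jD'$. It is therefore not surjective on that space.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jump}]
We construct an almost horizontal section of $D'$ across the circle, and then use the convexity of its norm.

On $I_{j'}$, for $j'=j-1,j$, put $H'=H\otimes\bar v_i^{-1}$. After rescaling, the vectors $h_a'=h_a\otimes\bar v_i^{-1}$ satisfy \eqref{orth} with exponents
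\[
\lambda'_{a,j'}=\lambda_{a,j'}+N_{i,j'}(y^*)=\nu_{i,j'}+O_0(\eps\sigma).
\]
Lemma \ref{almost} holds for $H'$ too, by Lemma \ref{rankone}. We now write $\Pi_l$ for the projection to $T^lH'$. Put $J^+=[x_j+2\eta,x_j+3\eta]$ and $J^-=[x_j-3\eta,x_j-2\eta]$.

\emph{Step 1: the section.} On $I_j$, the coordinates of $T^{-\lambda'_{a,j}}h_a'$ are bounded by $p^{O(M^4)}$. Keep their terms of degree between $-M^5$ and $M^5$, and multiply back by $T^{\lambda'_{a,j}}$. We obtain $\tilde h_a\in D'$, whose coordinates are Laurent polynomials with degrees $O_0(\sigma)$. On $J^+$ it satisfies $\|\tilde h_a-h_a'\|_x\leq p^{-cM^5}\|h_a'\|_x$. For $\xi\in L^n$ put
\[
\omega(\xi)=\frac{(1+T)t}{T}\sum_a\xi_a\tilde h_a\ \in\ Q_jD'.
\]
By Lemma \ref{index}, the map $D'\oplus L^n\to D'$, $(g,\xi)\mapsto\Theta g-\omega(\xi)$, has index $0$ and is not surjective. So its kernel contains some $(g,\xi)\neq0$. The $\tilde h_a$ are independent, so $g\neq0$. Write $\omega=\omega(\xi)$. Then $\log\|\omega\|_x$ varies by $O_0(\eta\sigma)$ on $J$.

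\emph{Step 2: $\omega$ is small on $J^+$.} Define $\mathcal R(\sum g_ah_a')=\sum\mathrm{Res}(g_a\,dt/t)h_a'$. This operator has norm at most $p^{O(M^4)}$ at each $x\in J^+$. The functional $\mathrm{Res}(\,\cdot\,dt/t)$ is invariant under $\Gamma$, and the coefficients of $\Theta$ sum to zero. By Lemma \ref{almost}, and since $v(\beta)\geq\sigma$, we get $\|\mathcal R\Theta g\|_x\leq p^{-c_0\eps\sigma}\|g\|_x$. On the other hand, $\mathcal R\omega$ equals $\sum\xi_ah_a'$ up to a relative error $p^{-cM^5}$. So $\|\omega\|_x\leq p^{O(M^4)}\|\mathcal R\omega\|_x$. Therefore
\begin{equation}\label{small}
\|\omega\|_x\leq p^{-c_0\eps\sigma}\|g\|_x
\end{equation}
for $x\in J^+$.

\emph{Step 3: if \eqref{small} holds at $x\in J^\pm$, then $\|g\|_x=\|\Pi_0g\|_x$.} On $J\cap I_{j'}$, the operator $\vartheta+\beta$ is bounded below by $|\beta|$ on each graded piece. As in Lemma \ref{split}, it is bounded below by $p^{-O(\sigma)}$ on $D'$. By \eqref{Theta}, $\log\|g\|_x=\log\|\omega\|_x+O(\sigma)$ there. So $\log\|g\|_x$ varies by $O(\sigma)$ on $J\cap I_{j'}$. This interval extends $J^\pm$ by $\eta$ at both ends. By \eqref{orth} we deduce
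\[
\log\|\Pi_lg\|_x\leq\log\|g\|_x+O(\sigma)-\eta|l|_\infty\qquad(x\in J^\pm).
\]
Thus $\|\Pi_lg\|_x\leq p^{-1}\|g\|_x$ for $|l|_\infty>M^{11}$.

Let $0<|l|_\infty\leq M^{11}$. On the $n$-dimensional space $T^lH'$, the operator $\vartheta$ is bounded and its eigenvalues have absolute value $|l|\geq M^{-11}$. So its inverse has norm at most $M^{O(1)}$. Hence $\|\Pi_lg\|_x\leq p^{O(M^4)}\|\vartheta g\|_x$. By \eqref{Theta} and \eqref{small}, this is again at most $p^{-1}\|g\|_x$. The claim follows.

\emph{Step 4: conclusion.} By Steps 2 and 3 and \eqref{orth}, the mean slope of $\log\|g\|_x$ on $J^+$ is $\nu_{i,j}+O_0(\eps\sigma)$. In particular it is $O_0(\sigma)$. By convexity, $\log\|g\|_x\geq\log\|g\|_{x_j+2\eta}-O_0(\eta\sigma)$ for $x\in J^-$. Since $\log\|\omega\|_x$ varies by $O_0(\eta\sigma)$, and $\eta$ is small in terms of $\eps$, inequality \eqref{small} also holds on $J^-$, with a smaller $c_0$. By Step 3, the mean slope of $\log\|g\|_x$ on $J^-$ is $\nu_{i,j-1}+O_0(\eps\sigma)$. By convexity it does not exceed the mean slope on $J^+$.
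\end{proof}

Lemma \ref{index} is where we really need $K$ to be unramified. For ramified $K$, the zeros of $t$ on one circle form several orbits under $\Gamma$. The index is then too negative for Step 1.

\section{Proof of Theorem \ref{main}}

It remains to prove Theorem \ref{bounded}. Fix $\eps$ and $\eta$ as in \S5. Let $Z$ be an irreducible component whose least slope over $\U$ is very large in terms of these choices. We derive a contradiction. Everything below is done at all places $\pp$ at once, and $j$ ranges over $j_0\leq j\leq j_0+f$.

\emph{The starting point.} Let $\sigma(r)$ be the least slope of $Z$ over $B(0,r)$. It is nondecreasing, and by Lemma \ref{max} with $\psi=1$ it is concave. So there is a least integer $r_0\geq0$ with $p^{r_0+1}\geq\sigma(r_0+1)^{4/5}$. It is large, and $p^{r_0}<\sigma(r_0)^{4/5}$. Put $\sigma=\sigma(r_0+1)$ and $M=\lceil\sigma^{1/10}\rceil$. Then $p^{r_0}\asymp M^8$.

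By Lemma \ref{max} there is a point $z_0\in Z$ of slope $\sigma$ that is $(r_0+1)$-generic at $0$. By Lemma \ref{split}, there are integers $\nu^0_{i,j}$ such that at $z_0$
\[
u_i(x)-u_{i-1}(x)=\nu^0_{i,j}x+\mathrm{const}+O(\log M)\qquad(x\in I_j).
\]
Lemma \ref{slopes} gives
\begin{equation}\label{nu}
\nu^0_{i,j}=O_0(\sigma),\qquad \nu^0_{i,j_0+f}=q\nu^0_{i,j_0}+O(\log M),\qquad\sum_i\nu^0_{i,j}=O(\log M).
\end{equation}

\emph{The weight.} We choose $y^*\in p^{r_0+1}\ZZ^d$, with entries of size $O(\sigma)$, such that the integers $\lambda^0_{i,j}=\nu^0_{i,j}-N_{i,j}(y^*)$ satisfy
\begin{equation}\label{gaps}
\lambda^0_{i,j}-\lambda^0_{i+1,j}=2\eps\sigma p^{j-j_0}+O_0(\eta\sigma).
\end{equation}
In case (H3a), solve these equations exactly over $\mathbb R$ for $j<j_0+f$, and round the solution. Rounding costs $O(M^8)$. The equations for $j=j_0+f$ follow from \eqref{nu}. In case (H3b), Lemma \ref{slopes} gives $v(\delta_i(p))=(x_{j_0+1}-x_{j_0})\nu^0_{i,j_0}+O_0(\eta\sigma)$. So $\nu^0_{i,j_0}+\nu^0_{n+1-i,j_0}$ is independent of $i$ up to $O_0(\eta\sigma)$. An arithmetic progression has the same symmetry, so $y^*$ again exists.

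The point $z_0$ is also $(r_0+1)$-generic at $y^*$. By Lemma \ref{split}, the $\lambda^0_{i,j}$ are exponents of $z_0$ relative to $y^*$.

\emph{Approaching the weight.} We claim that for $0\leq k\leq11$ there is a point $z_k\in Z$ that is $(r_0+M^k)$-generic at $y^*$ and has exponents $\lambda^0_{i,j}+O(M^5)$.

For any such point, the exponents are decreasing in $i$ by \eqref{gaps}. So \eqref{orth} and \eqref{wedge} give
\begin{equation}\label{incr}
(\text{increment of }u_i\text{ on }I_j)\leq(\nu^0_{1,j}+\dots+\nu^0_{i,j})|I_j|+O(M^5).
\end{equation}
By Lemma \ref{slopes}, it follows that $s(z_k)=O_0(\sigma)$.

Suppose $z_k$ is given, with $k<11$. For each $\pp$, each $j$ and each exponent, choose a function $\psi_{l,m}$ as in Proposition \ref{exponents}(ii). Let $\psi$ be the product of these functions, and apply Lemma \ref{max} with $\kappa=M^{-6}$. Lemma \ref{DR} gives $\Psi(r_0)\leq O(M^4)$, and the point $z_k$ gives $\Psi(r_0+M^k)\geq-O(M^4)$. By convexity,
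\[
\Psi(r_0+M^{k+1})\geq-O(M^5).
\]
Let $z_{k+1}$ be an $(r_0+M^{k+1})$-generic point at which this supremum is attained. Each factor of $\psi$ is bounded above by $p^{O(M^4)}$. Hence $s(z_{k+1})=O(M^{11})$, and each factor has absolute value at least $p^{-O(M^5)}$ at $z_{k+1}$. By Proposition \ref{exponents}(i), each exponent of $z_k$ is within $O(M^5)$ of an exponent of $z_{k+1}$. The $n$ exponents of $z_k$ are at least $\eps\sigma$ apart, so this accounts for all the exponents of $z_{k+1}$. The claim follows.

\emph{The contradiction.} Let $z=z_{11}$. It lies over $B(0,r_0+1)$, so $s(z)\geq\sigma=s(z_0)$. At both $z$ and $z_0$, Lemma \ref{slopes} gives
\[
s_i=\sum_{j=j_0+1}^{j_0+f}(\text{increment of }u_i\text{ on }I_j)+O_0(\eta\sigma).
\]
At $z_0$, inequality \eqref{incr} is an equality. Sum over $\pp$ and $i<n$. We see that at $z$ each inequality \eqref{incr} with $j>j_0$ is an equality up to $O_0(\eta\sigma)$. By \eqref{wedge}, this is hypothesis (b) of Proposition \ref{jump}. Hypothesis (a) follows from \eqref{nu} and \eqref{gaps}. Hence
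\[
\nu^0_{i,j}\geq\nu^0_{i,j-1}-O_0(\eps\sigma)\qquad(j_0<j\leq j_0+f).
\]
Summing over $j$ and using \eqref{nu}, we get $(q-1)\nu^0_{i,j_0}\geq-O_0(\eps\sigma)$ for every $i$. The sum of the $\nu^0_{i,j_0}$ is $O(\log M)$, so each of them is $O_0(\eps\sigma)$. By Lemma \ref{slopes}, $s_{\pp,i}(z_0)=O_0(\eps\sigma)$ for all $\pp$ and $i$. Thus $\sigma\leq C_0\eps\sigma$, with $C_0$ independent of $\eps$. This is false if $\eps$ was chosen small enough. Theorem \ref{bounded} follows, and with it Theorem \ref{main}. \qed

\begin{thebibliography}{BeCo08}
\small

\bibitem[AIP15]{AIP15} F. Andreatta, A. Iovita and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).

\bibitem[AIP16]{AIP16} F. Andreatta, A. Iovita and V. Pilloni, \emph{On overconvergent Hilbert modular cusp forms}, Ast\'erisque 382 (2016).

\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

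\bibitem[BC09]{BC09} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BP19]{BP19} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).

\bibitem[BeCo08]{BeCo08} L. Berger and P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Che04]{Che04} G. Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\mathrm{GL}_n$}, J. reine angew. Math. 570 (2004).

\bibitem[ChMe97]{ChMe97} G. Christol and Z. Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques II}, Ann. of Math. 146 (1997).

\bibitem[CM98]{CM98} R. Coleman and B. Mazur, \emph{The eigencurve}, London Math. Soc. Lecture Note Ser. 254 (1998).

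\bibitem[Con99]{Con99} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[DL16]{DL16} H. Diao and R. Liu, \emph{The eigencurve is proper}, Duke Math. J. 165 (2016).

\bibitem[Dwo97]{Dwo97} B. Dwork, \emph{On exponents of $p$-adic differential modules}, J. reine angew. Math. 484 (1997).

\bibitem[DGS]{DGS} B. Dwork, G. Gerotto and F. Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Stud. 133, 1994.

\bibitem[DR80]{DR80} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem[Han17]{Han17} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. reine angew. Math. 730 (2017).

\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

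\bibitem[Liu15]{Liu15} R. Liu, \emph{Triangulation of refined families}, Comment. Math. Helv. 90 (2015).

\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem[Pan]{Pan} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions}, arXiv:2012.11845.

\bibitem[RZ]{RZ} R. Ren and B. Zhao, \emph{Spectral halo for Hilbert modular forms}, arXiv:2005.14267.

\bibitem[Wang]{Wang} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\bibitem[Zel]{Zel} E. Zelmanov, \emph{Solution of the restricted Burnside problem for groups of odd exponent}, Izv. Akad. Nauk SSSR 54 (1990); \emph{for $2$-groups}, Mat. Sb. 182 (1991).

\bibitem[Zhu]{Zhu} Y. Zhu, \emph{Properness of the cuspidal Hilbert eigenvariety}, arXiv:2610.12605.

\end{thebibliography}
\end{document}
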